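\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bs}{\backslash}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\tL}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Nm}{\operatorname{N}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

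\begin{document}
\title[Concentration of torsion]{On the concentration of torsion in the
cohomology of arithmetic subgroups of $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subset\SL_3(\R)$ be the group of norm one units of an order in a
nine-dimensional central division algebra over $\Q$, or a congruence subgroup
of it. M\"uller and Pfaff conjectured that, along rays of highest weights, the
exponential growth of torsion in the cohomology of $\Gamma$ takes place in
degree three alone. We prove this conjecture. For the standard lattices our
bound in the remaining degrees has the optimal order of magnitude.
\end{abstract}

\maketitle

\section{Introduction}

Consider a semi-simple algebraic group $G$ which is anisotropic over $\Q$, its
symmetric space $\widetilde X$, and a torsion free arithmetic subgroup
$\Gamma\subset G(\Q)$. The quotient $X=\Gamma\bs\widetilde X$ is a closed
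manifold. If $M$ is a $\Gamma$-stable lattice in a rational representation of
$G$, the groups $H^j(\Gamma,M)$ are finitely generated. When $\widetilde X$ has
fundamental rank one, their torsion is expected to be large in the degree
$(\dim X+1)/2$ and small in every other degree.

Bergeron and Venkatesh \cite{BV} obtained exponential growth of torsion for
fixed strongly acyclic $M$ and shrinking $\Gamma$. Marshall and M\"uller
\cite{MaM} fixed $\Gamma$ and let $M$ grow. For compact arithmetic hyperbolic
$3$-manifolds they found the growth rate of $H^2$, and they bounded the
logarithms of the orders of $H^1$ and $H^3$ by $O(k\log k)$ in weight $k$. For
manifolds with cusps see \cite{PfR} and \cite{MR}. M\"uller and Pfaff \cite{MP}
passed to $\SO^0(p,q)$ and $\SL_3(\R)$. Their theorems determine the growth of
the alternating product of the orders $|H^j(\Gamma,M)|$, and they state the
behavior of the individual groups as conjectures. Our purpose is to prove their
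conjecture for $\SL_3(\R)$.

Let $D$ be a central division algebra of dimension nine over $\Q$ and put
$G=\SL_1(D)$. Then $G(\R)\cong\SL_3(\R)$ and $\dim\widetilde X=5$. Let
$\Gamma\subset G(\Q)$ be a congruence subgroup. The groups of
\cite[section 4]{MP}, which consist of the elements of reduced norm one in an
order of $D$, are of this kind. Since a cubic field has no roots of unity other
than $\pm1$, they are torsion free, and there is no need to pass to a subgroup.

Let $\omega_1,\omega_2$ be the fundamental weights. We fix a dominant weight
$\Lambda=\tau_1\omega_1+\tau_2\omega_2$ with $\tau_1\ne\tau_2$, and we write
$V_\Lambda(m)$ for the irreducible real representation of highest weight
$m\Lambda$. By \cite{Ti} there is an irreducible $\Q$-rational representation
$W_m$ of $G$ with
\[
W_m\otimes\R\cong V_\Lambda(m)^{\oplus a_m},
\]
where $a_m=1$ if $m\Lambda$ lies in the root lattice and $a_m=3$ otherwise. Let
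$M_m\subset W_m$ be a $\Gamma$-stable lattice. By \cite[Theorem 1.3]{MP} all
groups $H^j(\Gamma,M_m)$ are finite and
\begin{equation}\label{alt}
\sum_{j=0}^5(-1)^{j+1}\log|H^j(\Gamma,M_m)|
=\frac{\pi\vol(X)}{\vol(\widetilde X_d)}\,C(\Lambda)\,m\rk M_m+O(\rk M_m).
\end{equation}
Here $\widetilde X_d$ is the compact dual, $C(\Lambda)>0$ and
$C(\omega_i)=4/9$. (The multiplicity $a_m$ is suppressed in \cite{MP}. It is
needed for a stable lattice to exist, and it does not affect the proof of
\eqref{alt}, because the logarithm of the analytic torsion is additive.)

We call the sequence $(M_m)$ \emph{admissible} if all $M_m$ are preserved by one
and the same lattice in the Lie algebra of $G$. The standard lattices are
admissible. They are obtained by embedding $W_m$ in a tensor power
$D^{\otimes k}$ and intersecting with $\oo^{\otimes k}$, where $\oo$ is an order
containing $\Gamma$. Our main result reads as follows.

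\begin{thrm}\label{main}
Let $\Gamma\subset\SL_1(D)$ be a congruence subgroup, let $\Lambda$ be as above,
and let $M_m\subset W_m$ be arbitrary $\Gamma$-stable lattices. Then, as
$m\to\infty$,
\begin{equation}\label{main1}
\log|H^3(\Gamma,M_m)|=\frac{\pi\vol(X)}{\vol(\widetilde X_d)}\,C(\Lambda)\,
m\rk M_m+O(\rk M_m\cdot\log m)
\end{equation}
and
\begin{equation}\label{main2}
\log|H^j(\Gamma,M_m)|=O(\rk M_m\cdot\log m),\qquad j\neq3.
\end{equation}
For $j\ne 3$ every prime divisor of $|H^j(\Gamma,M_m)|$ is $O(m^2)$. If the
sequence $(M_m)$ is admissible, the factor $\log m$ can be omitted in
\eqref{main1} and \eqref{main2}.
\end{thrm}

For admissible lattices, therefore, the single group $H^3$ satisfies
\eqref{alt} with the same error term. The bound $O(\rk M_m)$ for $j\neq3$ cannot
be lowered in general. Indeed, if $\Gamma\subset1+N\oo$ and $M_m$ is standard,
then $\Gamma$ acts trivially on $M_m/NM_m$, so that
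$|H^1(\Gamma,M_m)|\ge N^{\rk M_m}$. For the fundamental weights we have
$\rk M_m=a_m(m+1)(m+2)/2$, and we obtain Conjecture 1.4 of \cite{MP}.

\begin{cor}
If $\Lambda=\omega_1$ or $\Lambda=\omega_2$, then
\[
\lim_{m\to\infty}\frac{\log|H^3(\Gamma,M_m)|}{a_m\,m^3}
=\frac{2\pi}{9\vol(\widetilde X_d)}\vol(X),
\]
and $\log|H^j(\Gamma,M_m)|=O(m^2\log m)$ for $j\ne3$.
\end{cor}

We now explain the method. By duality one has to bound $H^0$ and $H^1$ with
coefficients in $M_m\otimes\Q/\Z$ and in its analogue for the dual lattice. The
difficulty is $H^1$, which is tied to the congruence subgroup problem. Serre's
conjecture predicts a finite congruence kernel, but the published results on
this conjecture do not cover our groups; see \cite{PR} and \cite{Ra}. The recent
bounds of Slutsky \cite{Sl} for torsion in the first homology concern varying
lattices and trivial coefficients. We shall prove the part of Serre's conjecture
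that we need. Put
\begin{equation}\label{Pi}
\Pi=\varinjlim\Hom(\Gamma',\Q/\Z),
\end{equation}
where $\Gamma'$ runs through the congruence subgroups of $G(\Q)$.

\begin{prop}\label{finite}
The group $\Pi$ is finite.
\end{prop}

To prove this we take a random element $\gamma$ of large norm and evaluate the
Hecke translates of a character on powers of $\gamma$. If the translates at a
prime $\ell$ are distinct, then these values are nearly independent, by property
(T). On the other hand they are invariant under the centralizer of $\gamma$.
This forces the centralizer to be generated by $\gamma$ modulo $\ell$, up to
scalars. But the centralizer is a group of units of rank two in a cubic field,
and Kummer theory together with a large sieve shows that this cannot happen for
many $\ell$. Once Proposition \ref{finite} is known, the problem becomes local,
and we compare with Lie algebra cohomology in the spirit of \cite{La}. A
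reduction of the outer degrees to $p$-adic groups already occurs in \cite{MaM}.

We do not prove the full congruence subgroup property. Thus non-congruence
subgroups, which are not expected to exist, are not covered. Neither do we treat
the conjecture of \cite{MP} for $\SO^0(p,q)$.

Section \ref{prelim} contains the notation and the reduction to degrees zero and
one. In section \ref{random} we study the cubic fields generated by random
elements. Proposition \ref{finite} is proved in section \ref{characters}, and
Theorem \ref{main} in section \ref{local}.

\section{Preliminaries}\label{prelim}

From now on $\oo$ is a maximal order of $D$, and $\gL$ is the Lie ring of its
elements of reduced trace zero. Let $\Sigma$ be the set of primes at which $D$
ramifies. The letter $N$ denotes a positive integer divisible by $6$ and by the
primes in $\Sigma$. Put $\Gamma(N)=G(\Q)\cap(1+N\oo)$. By strong approximation,
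$G(\Q)$ is dense in $G(\A_f)$, and the closure of $\Gamma(N)$ is a product
$K(N)=\prod_pK_p$ with $K_p\cong\SL_3(\Z_p)$ for $p\nmid N$. Cohomology of
profinite groups is always continuous cohomology.

Let $\widehat G$ be the completion of $G(\Q)$ with respect to its arithmetic
subgroups. The congruence kernel $C$ is defined by the exact sequence
\[
1\to C\to\widehat G\to G(\A_f)\to1 .
\]
It is the intersection of the profinite completions of the groups $\Gamma(N)$.
Hence $\Pi$ is the Pontryagin dual of the largest abelian quotient of $C$. The
group $D^\times$ acts on $\Pi$ by $(g\phi)(\gamma)=\phi(g^{-1}\gamma g)$. Every
element of $\Pi$ is fixed by a congruence subgroup, so the action of $G(\Q)$
extends to an action of $G(\A_f)$ with open stabilizers.

We use property (T) in the following quantitative form, see \cite{Oh}. There are
$0<\delta<1$ and a Sobolev norm $\mathcal S$ of fixed order such that
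\begin{equation}\label{decay}
|\langle R(g)v,v'\rangle|\ll\|g\|^{-\delta}\,\mathcal S(v)\,\mathcal S(v')
\end{equation}
for all unitary representations $R$ of $\SL_3(\R)$ without non-zero invariant
vectors and all smooth vectors $v,v'$. Property (T) also implies that
$\Gamma(N)^{\rm ab}$ is finite.

Now let $M=M_m$, $n=\rk M$, and $A=M\otimes\Q/\Z=\bigoplus_pA_p$. Define $A^*$
in the same way from the dual lattice. The rational cohomology vanishes. Thus
$H^0(\Gamma,M)=0$, and the Bockstein sequence and Poincar\'e duality give
\begin{equation}\label{dual}
|H^{i+1}(\Gamma,M)|=|H^i(\Gamma,A)|,\qquad
|H^{5-i}(\Gamma,M)|=|H_i(\Gamma,M)|=|H^i(\Gamma,A^*)|.
\end{equation}
The cases $i=0,1$ account for all remaining degrees except the third.

\begin{lem}\label{toloc}
Assume that $\Pi$ is finite and $\Gamma=\Gamma(N)$. Then
$H^0(\Gamma,A)=\bigoplus_pH^0(K_p,A_p)$, and $\bigoplus_pH^1(K_p,A_p)$ is a
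subgroup of $H^1(\Gamma,A)$ whose index divides
$(|\Pi|\cdot|\Gamma^{\rm ab}|)^n$.
\end{lem}
\begin{proof}
Each finite submodule of $A$ is fixed by a congruence subgroup. This gives the
first assertion, and it shows that
$\varinjlim H^1(\Gamma',A)\cong\Pi^n$. So inflation and restriction yield an
exact sequence
\[
0\to H^1(K(N),A)\to H^1(\Gamma,A)\to\Pi^n .
\]
Furthermore
$H^1(K(N),A_p)=H^1(K_p,A_p)\oplus\Hom(\prod_{q\ne p}K_q,A_p^{K_p})$. The sum
over $p$ of the second summands embeds in $\Hom(\Gamma^{\rm ab},(\Q/\Z)^n)$.
\end{proof}

Lastly we list three facts about totally real cubic fields $L$. The class
number, regulator and discriminant satisfy Landau's bound
$h_LR_L\ll_\varepsilon d_L^{1/2+\varepsilon}$. There are $O(Y)$ such fields with
$d_L\le Y$, see \cite{D}. Non-zero vectors of the lattice
$\log|\cO_L^\times|\subset\R^2$ have length bounded below by an absolute
constant. In particular, for $T\geq 2$, the field $L$ has $O(\log^2T)$ units all
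of whose conjugates are $O(T)$.

\section{Random elements of $\Gamma(N)$}\label{random}

We fix $N$ and write $\Gamma_1=\Gamma(N)$. We count elements by means of mixing,
as in \cite{EM}. Let $\beta\ge0$ be a non-zero smooth function on $\SL_3(\R)$
whose support $B_0$ is a sufficiently small neighborhood of $1$. For large $T$
put $a_T=\diag(2T,T,1/(2T^2))$, and let $\bP=\bP_T$ be the probability measure
on $\Gamma_1$ proportional to
\[
w_T(\gamma)=\int_{\SL_3(\R)}\beta(x)\beta(\gamma^{-1}xa_T)\,dx .
\]

\begin{lem}\label{equi}
Let $\Gamma_2\subset\Gamma_1$ be a normal subgroup of finite index, $\chi$ a
unitary character of $\Gamma_2$, and $\gamma_0\in\Gamma_1$. Uniformly in these
data,
\[
\sum_{w\in\Gamma_2}\chi(w)\bP(w\gamma_0)=O(T^{-\delta})+
\begin{cases}[\Gamma_1:\Gamma_2]^{-1},&\chi=1,\\0,&\chi\ne1.\end{cases}
\]
Moreover $\bP(\gamma)\ll T^{-6}$ for every $\gamma\in\Gamma_1$.
\end{lem}
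\begin{proof}
Let $\sigma$ be a unitary representation of $\Gamma_1$. To a vector $v$ attach
the vector $F_v(x)=\sum_\gamma\beta(\gamma^{-1}x)\sigma(\gamma)v$ of the induced
representation $R$ of $\SL_3(\R)$. Then $\mathcal S(F_v)\ll\|v\|$, and by
unfolding
\[
\langle R(a_T)F_v,F_{v'}\rangle
=\sum_\gamma w_T(\gamma)\langle\sigma(\gamma)v,v'\rangle .
\]
If $\sigma$ has no invariant vectors, this is $O(T^{-\delta}\|v\|\|v'\|)$ by
\eqref{decay}. For $\sigma=1$ we find that the total mass of $w_T$ is a positive
constant plus $O(T^{-\delta})$. The function which equals $\chi(w)$ at
$w\gamma_0$ and vanishes off $\Gamma_2\gamma_0$ is a matrix coefficient of unit
vectors in $\operatorname{Ind}_{\Gamma_2}^{\Gamma_1}\chi$. This proves the first
claim.

With $B_1=B_0^{-1}B_0$ we have $w_T(\gamma)\ll\vol(B_1\cap a_TB_1a_T^{-1})$. The
entries $(3,1)$ and $(3,2)$ of a matrix in this set are $O(T^{-3})$, whence the
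second claim.
\end{proof}

Consequently, the probability of any condition on $\gamma$ modulo an integer $k$
differs from its Haar measure in $K(N)$ by $O(k^9T^{-\delta})$.

Let $\gamma$ lie in the support of $\bP$. Then $\gamma/T$ is close to
$\diag(2,1,0)$. Hence $\gamma$ has distinct real eigenvalues, and it is
conjugated to a diagonal matrix with decreasing entries by an element of a fixed
compact set. The field $L_\gamma=\Q(\gamma)$ is totally real and cubic. The
characteristic polynomial $P_\gamma=x^3-ax^2+bx-1$ has $a\asymp T$ and
$b\ll T^2$. Its discriminant is
\[
\Delta_\gamma=a^2b^2-4a^3-4b^3+18ab-27=f_\gamma^2\,d_{L_\gamma}\ll T^6,
\qquad f_\gamma=[\cO_{L_\gamma}:\Z[\gamma]].
\]
We wish to show that $f_\gamma$ is usually bounded. We begin with an estimate
for an orbital integral. The idea of comparing it with a sum over ideals is
taken from Yun \cite{Yu}.

\begin{lem}\label{orbital}
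Let $\cO$ be the maximal order of an \'etale cubic $\Q_\ell$-algebra, and let
$R=\Z_\ell[\gamma]\subset\cO$ have index $\ell^v$. The number $n_\ell$ of
$R$-lattices $I$ with $I\cO=\cO$ is $O((v+1)^3\ell^v)$, with an absolute
constant. If $v=0$, then $n_\ell=1$.
\end{lem}
\begin{proof}
We first count the ideals of index $\ell^k$ in $R$. Such an ideal has a basis
$h_0,h_1,h_2$, where $h_i$ is a polynomial in $\gamma$ of degree $i$ with
leading coefficient $\ell^{k_i}$, and $k_0+k_1+k_2=k$. Stability under $\gamma$
gives $k_0\ge k_1\ge k_2$ and
\[
\ell^{k_0-k_1}h_1\in\gamma h_0+\Z_\ell h_0,\qquad
\ell^{k_1-k_2}h_2\in\gamma h_1+\Z_\ell h_0+\Z_\ell h_1 .
\]
For given $k_i$ this leaves at most $\ell^{k_0-k_1}\ell^{2(k_1-k_2)}\le\ell^k$
ideals, so there are at most $(k+1)^2\ell^k$ in all. The trace dual of $R$ is
principal. Hence the same bound holds for the number of $R$-lattices
$J\supset R$ with $[J:R]=\ell^k$.

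Normalize $\vol(\cO)=1$, and put $c=5^{-9}$ and
$\cU=\{u\in\cO:|\Nm u|_\ell\ge c\}$. If $I\cO=\cO$, then $I$ lies in none of the
at most three maximal ideals of $\cO$. For $\ell\ge7$ the non-units therefore
occupy at most $3/7$ of $I$. For $\ell\le5$ the elements having a component
divisible by $\ell^3$ occupy at most $3/8$ of $I$. In both cases
$\vol(I\cap\cU)\ge\vol(I)/2$. For $u\in I\cap\cU$ the lattice $J=u^{-1}I$
contains $R$, with index $\ell^v\vol(I)/|\Nm u|_\ell\le\ell^v/c$. Thus
\[
\frac{n_\ell}2\le\int_{\cU}\sum_{I\ni u}\frac{du}{\vol(I)}
\le\frac{\ell^v}{c}\sum_{[J:R]\le\ell^v/c}\frac1{[J:R]}\ll(v+1)^3\ell^v .
\qedhere
\]
\end{proof}

\begin{lem}\label{fibre}
For every polynomial $P$ we have
$\bP(P_\gamma=P)\ll_\varepsilon T^{-3+\varepsilon}$.
\end{lem}
\begin{proof}
By Lemma \ref{equi} we must show that the support of $\bP$ contains
$O(T^{3+\varepsilon})$ elements with characteristic polynomial $P$. Fix one of
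them, $\gamma_0$, and put $L=L_{\gamma_0}$. The others are of the form
$\gamma=d\gamma_0d^{-1}$ with $d\in D^\times$ determined modulo $L^\times$. The
lattice $\oo d$ is a left $\oo$-module and a right $\Z[\gamma_0]$-module.

At a prime $\ell\notin\Sigma$, Morita equivalence identifies such lattices with
$\Z_\ell[\gamma_0]$-lattices in $L\otimes\Q_\ell$. At $\ell\in\Sigma$ they are
the powers of the maximal ideal of $\oo\otimes\Z_\ell$. So the lattices
$\oo d\,\cO_L$ fall into at most $3^{|\Sigma|}h_L$ classes modulo $L^\times$. We
normalize $d$ so that $\oo d\,\cO_L$ belongs to a fixed set of representatives.
By Lemma \ref{orbital} there remain $O(h_Lf_{\gamma_0}^{1+\varepsilon})$
possibilities for $\oo d$.

We may still multiply $d$ on the right by a unit of $L$. Since $\gamma$ and
$\gamma_0$ are diagonalized by bounded matrices, $d=xt$ with $x$ in a fixed
compact subset of $\SL_3(\R)$ and $t\in(L\otimes\R)^\times$. We choose the unit
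so that $t/|\Nm t|^{1/3}$ lies in one of $O(R_L)$ translates of a fixed compact
subset of $(L\otimes\R)^\times\cong(\R^\times)^3$. If $d$ and $d'$ give the same
lattice and the same translate, then $d'd^{-1}$ is a bounded element of
$\oo^\times$. The number of $\gamma$ is therefore
$\ll h_LR_Lf_{\gamma_0}^{1+\varepsilon}\ll\Delta_{\gamma_0}^{1/2+\varepsilon}$.
\end{proof}

\begin{prop}\label{index}
There is $B$, depending only on $\Gamma_1$, such that
$\bP(f_\gamma\le B)\ge3/4$ for all large $T$.
\end{prop}
\begin{proof}
Put $\kappa=\delta/20$ and let $z>N$ be a constant. We estimate the probability
that a prime $q>z$ divides $f_\gamma$, in which case $q^2\mid\Delta_\gamma$.

\emph{The range $z<q\le T^\kappa$.} The discriminant is squarefree as a
polynomial in $a,b$, and the map $\gamma\mapsto(a,b)$ is smooth outside a subset
of codimension three of $\SL_3$. So the hypersurface $\Delta=0$ in $\SL_3$ is
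reduced, and the condition $q^2\mid\Delta$ has Haar measure $O(q^{-2})$. This
range contributes $O(z^{-1}+T^{19\kappa-\delta})$.

\emph{The range $T^\kappa<q\le T^{7/4}$.} Fix $a$. As a cubic polynomial in $b$,
$\Delta$ has leading coefficient $-4$ and discriminant $16(a^3-27)^3\neq0$. If
$q\nmid a^3-27$, it has at most three roots modulo $q^2$, which gives
$O(T^2/q^2+1)$ values of $b$. Only $O(1)$ primes of the range divide $a^3-27$,
and each gives $O(T^2/q+1)$ values. Altogether we obtain $O(T^{3-\kappa})$
polynomials.

\emph{The range $q>T^{7/4}$.} Here $d_{L_\gamma}\ll T^{5/2}$. By the facts
listed at the end of section \ref{prelim}, this leaves $O(T^{5/2}\log^2T)$
polynomials.

By Lemma \ref{fibre} the last two ranges contribute $o(1)$. We fix $z$ so that
the three ranges together contribute less than $1/8$ for large $T$. The zero set
of $\Delta$ in $K_q$ has measure zero. So there is $k$ such that, for large $T$,
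the probability that $q^k\mid\Delta_\gamma$ for some $q\le z$ is less than
$1/8$. Take $B=\prod_{q\le z}q^k$.
\end{proof}

\section{Characters of congruence subgroups}\label{characters}

Keep the notation of section \ref{random}. Fix a prime $p$ and a homomorphism
$\phi\colon\Gamma_1\to\F_p$, which we also regard as an element of $\Pi[p]$.

Let $\ell\nmid pN$ be a prime. The right ideals of $\oo$ of reduced norm $\ell$
form a projective plane $\Omega$ over $\F_\ell$. The group $\Gamma_1$ acts on it
transitively, through its quotient $\SL_3(\F_\ell)$. We write $\bar\gamma$ for
the image of $\gamma$ in this quotient and put $\Gamma_2=\Gamma(N\ell)$. By
Eichler's theorem \cite[\S34]{Re} these ideals are principal. Fix a generator
$g$ of one of them, and write each $x\in\Omega$ as $g_x\oo$ with
$g_x\in\Gamma_1g$. If $\gamma\in\Gamma_1$ fixes $x$, then
$g_x^{-1}\gamma g_x\in\Gamma_1$, because $g_x$ is a unit at the primes dividing
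$N$. We put $\phi_x(\gamma)=\phi(g_x^{-1}\gamma g_x)$. This does not depend on
the choice of $g_x$, and
\begin{equation}\label{equivar}
\phi_{\eta x}(\eta\gamma\eta^{-1})=\phi_x(\gamma),\qquad\eta\in\Gamma_1 .
\end{equation}

We call $\ell$ \emph{exceptional} if the restrictions $\phi_x|_{\Gamma_2}$ are
not all equal. If $\ell$ is not exceptional, then $\Gamma_1$ fixes $g\phi\in\Pi$.
In that case $\phi$ is fixed by the two distinct maximal compact subgroups
$K_\ell$ and $g^{-1}K_\ell g$, and hence by the group $G(\Q_\ell)$ which they
generate.

\begin{lem}\label{cyclic}
Let $\ell$ be exceptional, and let $Z$ be the center of $\SL_3(\F_\ell)$.
Consider the event that $\bar\gamma$ has three distinct eigenvalues in $\F_\ell$
and that $\bar\eta\notin\langle\bar\gamma\rangle Z$ for some
$\eta\in\Gamma_1\cap L_\gamma$. Its probability is
$O(\ell^22^{-\ell/2}+\ell^{10}T^{-\delta})$.
\end{lem}
\begin{proof}
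Fix a coset $\Gamma_2\gamma_0$ such that the centralizer $H$ of $\bar\gamma_0$ is
a split torus. Let $\Omega_0\subset\Omega$ be the complement of the three
$H$-stable lines. The group $H/Z$ acts freely on $\Omega_0$, and
$|\Omega_0|=(\ell-1)^2$.

We claim that the characters $\phi_x|_{\Gamma_2}$, $x\in\Omega_0$, are linearly
independent. By \eqref{equivar} the linear relations form an
$\SL_3(\F_\ell)$-submodule of $\overline\F_p[\Omega]$. A non-zero relation
supported in $\Omega_0$ is a non-constant function on an affine plane
$\Omega_1\supsetneq\Omega_0$. Since $\ell\ne p$, we can decompose it under the
translations of $\Omega_1$, and we find that some non-trivial additive character
of $\Omega_1$ is a relation. Applying $\SL_2(\F_\ell)$, we see that all of them
are. Hence $\phi_x=\phi_y$ on $\Gamma_2$ for $x,y\in\Omega_1$, and by double
transitivity for all $x,y\in\Omega$. This contradicts our assumption on $\ell$.

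Let $k\le\ell-1$ be the order of $\bar\gamma_0$ in $H/Z$. For
$\gamma\in\Gamma_2\gamma_0$ and $x\in\Omega_0$ put
$\Phi_\gamma(x)=\phi_x(\gamma^k)$. By \eqref{equivar} the function
$\Phi_\gamma$ is invariant under every element of $\Gamma_1$ commuting with
$\gamma$. In particular it lies in the space $\mathcal F$ of $\F_p$-valued
functions on $\Omega_0/\langle\bar\gamma_0\rangle$, and
$\dim\mathcal F\ge\ell-1$. For $w\in\Gamma_2$ we have
\[
\Phi_{w\gamma_0}(x)=\Phi_{\gamma_0}(x)+\sum_{i=0}^{k-1}\phi_{\gamma_0^{-i}x}(w).
\]
By the claim, $w\mapsto\Phi_{w\gamma_0}-\Phi_{\gamma_0}$ is a surjective
homomorphism $\Gamma_2\to\mathcal F$.

If $t\in H\setminus\langle\bar\gamma_0\rangle Z$, then $t$ has no fixed point on
$\Omega_0/\langle\bar\gamma_0\rangle$. So the $t$-invariant functions have
codimension at least $(\ell-1)/2$ in $\mathcal F$. Detecting this subspace by
characters and using Lemma \ref{equi}, we get
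\[
\bP\bigl(\gamma\in\Gamma_2\gamma_0,\ \Phi_\gamma\text{ is $t$-invariant}\bigr)
\le\frac{p^{-(\ell-1)/2}}{[\Gamma_1:\Gamma_2]}+O(T^{-\delta}).
\]
It remains to sum over at most $\ell^2$ elements $t$ and at most
$[\Gamma_1:\Gamma_2]\le\ell^8$ cosets.
\end{proof}

With $B$ as in Proposition \ref{index}, we fix a prime $r>2(NB)^3$. The next
proof uses Linnik's device of applying a large sieve inequality to products of
small primes, compare \cite{DK}.

\begin{prop}\label{density}
The exceptional primes $\ell\equiv1\pmod r$ have density zero.
\end{prop}
\begin{proof}
Suppose not. Then there are arbitrarily large $y$ for which the set $\cP$ of
these primes in $(y/2,y]$ satisfies $|\cP|\gg y/\log y$. Put $T=y^{20/\delta}$.
We call $\gamma$ in the support of $\bP_T$ \emph{good} if the following
conditions hold.
\begin{enumerate}
\item[(a)] $f_\gamma\le B$.
\item[(b)] The event of Lemma \ref{cyclic} occurs for no $\ell\in\cP$.
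\item[(c)] For at least $|\cP|/(12r^2)$ primes $\ell\in\cP$, the polynomial
$P_\gamma$ has three distinct roots in $\F_\ell$, all of which are $r$-th
powers.
\end{enumerate}
Condition (b) has probability $1-o(1)$. The condition on $\ell$ in (c) has
probability $1/(6r^2)+O(1/y)$, and for distinct primes these conditions are
pairwise independent up to $O(y^{18}T^{-\delta})$. By Chebyshev's inequality,
(c) has probability $1-o(1)$. So $\gamma$ is good with probability at least
$1/2$. By Lemma \ref{fibre}, each isomorphism class of fields $L_\gamma$ has
probability $O(T^{-3+\varepsilon}\log^2T)$. Hence there is a set $\mathcal G$ of
good elements with pairwise non-isomorphic fields such that
\begin{equation}\label{many}
|\mathcal G|\ge T^2 .
\end{equation}

Let $\gamma\in\mathcal G$ and $L=L_\gamma$. Put
$e=2|(\cO_L/Nf_\gamma\cO_L)^\times|$, so that $e<r$. The $e$-th power of a unit
of $L$ has norm one and lies in $1+N\Z[\gamma]$, hence in $\Gamma_1$. Thus the
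image of $\Gamma_1\cap L$ in $L^\times/L^{\times r}$ has dimension two, and we
can choose
\begin{equation}\label{eta}
\eta\in\Gamma_1\cap L,\qquad\eta\notin\gamma^{\Z}L^{\times r}.
\end{equation}
Let $F$ be obtained from the Galois closure of $L$ by adjoining $\zeta_r$ and
$\gamma^{1/r}$. Let $\psi$ be the Hecke character of $F$ given by the $r$-th
power residue symbol of $\eta$. We define a multiplicative function
$\lambda_\gamma$, supported on the squarefree integers prime to
$r\Delta_\gamma$, by
\[
\lambda_\gamma(\ell)=\sum_{\Nm\mathfrak l=\ell}\psi(\mathfrak l),
\]
where $\mathfrak l$ runs through primes of $F$. Then
$|\lambda_\gamma(\ell)|\le d:=6r^2$.

Suppose that this sum is not empty for some $\ell\in\cP$ not dividing
$\Delta_\gamma$. Then $P_\gamma$ has three distinct roots in $\F_\ell$. By (b)
we have $\eta\equiv\zeta\gamma^j$ modulo $\ell\cO_L$ with $\zeta^3=1$. As
$\gamma$ is an $r$-th power in $F$ and $r\ne3$, every term of the sum equals
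$1$. The primes in (c) split completely in $F$. We conclude that
\begin{equation}\label{bias}
\lambda_\gamma\ge0\ \text{ on }\cP,\qquad
\lambda_\gamma(\ell)\ge1\ \text{ for at least $|\cP|/(12r^2)$ primes }
\ell\in\cP .
\end{equation}

Next let $\gamma'\in\mathcal G$ be different from $\gamma$, and mark its data by
a prime. Write $F\otimes F'=\prod_iF_i$ as a product of fields, and put
$\psi_i=(\psi\circ\Nm_{F_i/F})(\bar\psi'\circ\Nm_{F_i/F'})$. This is a power
residue character of $\eta\eta'^{\,j}$ for some $j$. We show that it is
non-trivial. Let $E\subset F_i$ be generated by $\zeta_r$ and the Galois
closures of $L$ and $L'$. If $\psi_i=1$, Kummer theory gives
$\eta\eta'^{\,j}\gamma^u\gamma'^{\,v}\in E^{\times r}$ for some integers $u,v$.
The cubic fields $L,L'$ are not isomorphic, so $[LL':L]=3$, and $\eta'$ and
$\gamma'$ have norm $1$ in $LL'/L$. Taking the norm from $E$ to $L$, we get
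$(\eta\gamma^u)^{[E:L]}\in L^{\times r}$. Since $r\nmid[E:L]$, this contradicts
\eqref{eta}.

The functions $L(s,\psi_i)$ are therefore entire. All fields involved have
bounded degree and are unramified outside $r\Delta_\gamma\Delta_{\gamma'}$, so
their discriminants and the conductors are $T^{O(1)}$. Comparing Euler factors,
we obtain
\[
\sum_{\nu\ge1}\lambda_\gamma(\nu)\overline{\lambda_{\gamma'}(\nu)}\,\nu^{-s}
=U(s)\prod_iL(s,\psi_i),
\]
where $U(s)$ is holomorphic and bounded by $T^{O(1)}$ for
$\operatorname{Re}s\ge3/4$. Mellin inversion and the convexity bound
\cite[Chapter 5]{IK} now give, with $c$ depending only on $r$,
\begin{equation}\label{offdiag}
\sum_\nu\lambda_\gamma(\nu)\overline{\lambda_{\gamma'}(\nu)}\,e^{-\nu/x}
\ll x^{3/4}T^{c},\qquad x\ge2 .
\end{equation}
For $\gamma=\gamma'$ the same sum is $O(x\log^{d^2}x)$, by the standard estimate
for sums of divisor functions.

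Fix an integer $k\ge160c/\delta$ and put $x=y^k$, so that $T^c\le x^{1/8}$. Let
$\cN\subset[1,x]$ be the set of products of $k$ distinct primes from $\cP$. Then
$|\cN|\gg x/\log^kx$. By \eqref{bias} we have
$\sum_{\nu\in\cN}\lambda_\gamma(\nu)\gg|\cN|$ for each $\gamma\in\mathcal G$.
The Cauchy--Schwarz inequality and \eqref{offdiag} imply
\[
|\mathcal G|^2|\cN|\ll
\sum_\nu e^{-\nu/x}\Bigl|\sum_{\gamma\in\mathcal G}\lambda_\gamma(\nu)\Bigr|^2
\ll|\mathcal G|\,x\log^{d^2}x+|\mathcal G|^2x^{7/8}.
\]
Thus $|\mathcal G|\ll(\log T)^{k+d^2}$, contrary to \eqref{many}.
\end{proof}

To pass from many primes to all primes we use the approximation property of
tori. This idea comes from the work of Prasad and Rapinchuk \cite{PR}; see also
\cite{Ra}.

\begin{lem}\label{tori}
Let $\Pi'\subset\Pi$ be a $G(\A_f)$-submodule with Pontryagin dual $W$, and let
$r\ge1$. Let $S$ be a set of primes outside $\Sigma$ which contains the primes
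$\equiv1\pmod r$, apart from a set of density zero. Assume that $G(\Q_\ell)$
acts trivially on $W$ for all $\ell\in S$. Then there is a closed subgroup
$W_0\subset W$, fixed pointwise by $G(\A_f)$, such that $k^{3\varphi(r)}$ acts
trivially on $W/W_0$ for all primes $q\notin S$ and all $k\in G(\Z_q)$. Here
$\varphi$ is Euler's function.
\end{lem}
\begin{proof}
Let $E$ be the quotient of $\widehat G$ which is an extension of $G(\A_f)$ by
$W$. Write $G(\A_f)=G_S\times G^S$, and let $E_S,E^S$ be the preimages of the
two factors. Let $R$ be the closure of the commutator subgroup of $E_S$. It maps
onto $G_S$, since $G_S$ is topologically perfect and $W$ is compact. As $W$ is
central in $E_S$, the commutator with an element of $E^S$ is a homomorphism
$E_S\to W$. So $E^S$ centralizes $R$, and $W_0=W\cap R$ is central in $E$. The
group $E/R$ is an extension of $G^S$ by $W/W_0$. Let $\widetilde K\subset E/R$
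be the preimage of $\prod_{q\notin S}G(\Z_q)$. It is compact, open and
metrizable, and the image of $G(\Z)=G(\Q)\cap\oo$ is dense in it.

Let $w\in W/W_0$. By continuity we may assume that $k$ is regular semi-simple.
Choose regular elements $t_j\to1$ in the centralizer of $k$ in $G(\Z_q)$, with
lifts $\tilde t_j\to w$ in $\widetilde K$. Choose $\gamma_j\in G(\Z)$ very close
to $\tilde t_j$. Then $\gamma_j\to w$, and the centralizer of $\gamma_j$ in
$G(\Z_q)$ contains an element $k_j$ such that $k_j\to k$.

Put $L=\Q(\gamma_j)$. By Chebotarev's theorem, an abelian extension of $L$ in
which all primes above $S$ split completely is contained in $L(\zeta_r)$. By
class field theory, the closure of $L^\times$ in the group of finite ideles
prime to $S$ then contains all $\varphi(r)$-th powers, and in particular
$k_j^{\varphi(r)}$. Applying the map $u\mapsto u^3/\Nm u$, we find
$\eta_j\in G(\Q)$ commuting with $\gamma_j$ such that
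$\eta_j\to k^{3\varphi(r)}$ in $G^S$. A limit point of $(\eta_j)$ in
$\widetilde K$ is a lift of $k^{3\varphi(r)}$ which commutes with $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Any element of $\Pi[p]$ is represented by some $\phi\colon\Gamma(N)\to\F_p$. Let
$\Pi'$ be the $G(\A_f)$-module it generates, and let $S$ be the set of
$\ell\notin\Sigma$ for which $G(\Q_\ell)$ fixes $\phi$. Being normal in
$G(\A_f)$, these groups act trivially on $\Pi'$. By Proposition \ref{density} we
may apply Lemma \ref{tori}. Since $pW=0$, it shows that $k^{3p\varphi(r)}$ acts
trivially on $\Pi'$ for $q\notin S$ and $k\in G(\Z_q)$. Proper normal subgroups
of $\SL_3(\Q_q)$ are central, so $S$ consists of all primes outside $\Sigma$.

Thus for $\ell\notin\Sigma$ the group $G(\Q_\ell)$ acts trivially on every
$\Pi[p]$. It is perfect, so by induction it acts trivially on every $\Pi[p^j]$,
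and hence on $\Pi$. We apply Lemma \ref{tori} once more, with $\Pi'=\Pi$ and
$r=1$. For $q\in\Sigma$ the cubes generate an open subgroup of $G(\Z_q)$ which
acts trivially on $W_0$ and on $W/W_0$. The closure of its commutator subgroup
is open and acts trivially on $W$. So $\Pi$ is fixed by $K(N)$ for some $N$, and
the Hochschild--Serre spectral sequence gives an exact sequence
\[
\Hom(\Gamma(N),\Q/\Z)\to\Pi\to H^2(K(N),\Q/\Z).
\]

The group on the left is finite. To treat the one on the right, write $K(N)$ as
the product of the groups $K_p$, $p\mid N$, and a direct factor of
$\SL_3(\widehat\Z)$. Each $K_p$ is a compact $p$-adic Lie group with semi-simple
Lie algebra, so $H^i(K_p,\Q/\Z)$ is finite for $i=1,2$ by \cite{La}. The same
holds for $\SL_3(\widehat\Z)$. Indeed, this is the profinite completion of
$\SL_3(\Z)$ by \cite{BLS}, so its $H^1$ and $H^2$ embed in those of $\SL_3(\Z)$,
which is perfect and has finite Schur multiplier \cite{vdK}. The K\"unneth
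formula completes the proof.
\end{proof}

\section{Local estimates and the proof of Theorem \ref{main}}\label{local}

We fix $N$ and return to $M=M_m$, $n=\rk M$ and $A$. Put $M_p=M\otimes\Z_p$.
Implied constants are independent of $m$, of the lattice and of $p$.

We identify the weight lattice with $\Z^2$. The weights of $V_\Lambda(m)$ have
size $O(m)$ and multiplicity at most $m\min(\tau_1,\tau_2)+1$. This is
$O(n/m^2)$ by Weyl's dimension formula. So for $k\geq 1$, the number of weights
of $W_m$ in a given residue class modulo $k$, counted with multiplicity, is
\begin{equation}\label{weights}
O\bigl(n(k^{-2}+m^{-2})\bigr).
\end{equation}
Let $X_1,\dots,X_8$ be a basis of $\gL$. We fix a positive multiple
$\sum b_{kl}X_kX_l$ of the Casimir element which has integral coefficients and
acts on each $W_m$ by an integer $\omega$. Then $\omega\asymp m^2$.

For $i=0,1$ let $\mu_p$ be the minimal number of generators of the finite group
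$H^i(K_p,A_p)$. We first bound $\mu_p$.

\begin{lem}\label{generators}
There is a constant $c_1$ with the following property. One has $\mu_p\ll n/p^2$
for $p\le c_1m$, and $\mu_p\ll n/m^2$ for $p>c_1m$. If $p>c_1m$ and
$p\nmid\omega$, then $\mu_p=0$.
\end{lem}
\begin{proof}
The $p$-torsion subgroup of $H^i(K_p,A_p)$ is a quotient of $H^i(K_p,M/pM)$, so
we estimate the dimension of the latter. For $p\mid N$ it is $O(n)$, because
$K_p$ is topologically finitely generated.

Let $p\nmid N$. Restriction to an Iwahori subgroup $I$ is injective. The
composition factors of $M/pM$ over $I$ are the characters of the diagonal torus
of $\SL_3(\F_p)$ given by the weights. The Frattini quotient of the pro-$p$
Sylow subgroup of $I$ has bounded dimension, and the characters of the torus
occurring in it are roots or trivial. So each composition factor contributes
$O(1)$, and it contributes nothing unless its weight is congruent modulo $p-1$
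to zero or to a root. The two bounds now follow from \eqref{weights}.

Finally let $0\to M/pM\to Y\to\F_p\to0$ be an extension of $K_p$-modules. Let
$e_{jk}\in\SL_3(\Z)\subset K_p$ be the elementary matrices. For each ordering of
the coordinates, the augmentation ideal of the unitriangular subgroup of
$\SL_3(\Z)$ is nilpotent on $M_p$, and hence on $Y$, of index $O(m)$. If
$p>c_1m$ with $c_1$ large, the operators $E_{jk}=\log e_{jk}$ on $Y$ are
therefore defined, and the commutator relations of the $e_{jk}$ become
\[
[E_{jk},E_{kl}]=E_{jl},\qquad[E_{jk},E_{jl}]=[E_{jl},E_{kl}]=0
\]
for distinct $j,k,l$. These relations define $\mathfrak{sl}_3(\F_p)$. The
Casimir operator of this Lie algebra commutes with $e_{jk}=\exp E_{jk}$, hence
with $K_p$. It acts on $M/pM$ by a unit multiple of $\omega$, and on $\F_p$ by
zero. If $p\nmid\omega$, then $M/pM$ has no invariants, and the kernel of the
Casimir operator splits the extension.
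\end{proof}

Next we bound the orders of the generators. Let
$C^\bullet=\Hom(\bigwedge^\bullet\gL,M)$, and let $d_i$ be the differentials of
the Lie algebra complex $C^\bullet\otimes\Q$. With $\iota$ denoting contraction,
put $h=\sum b_{kl}X_k\,\iota(X_l)$, where $X_k$ acts on the coefficients. Then
\begin{equation}\label{homotopy}
dh+hd=\omega,\qquad d\,\iota(X)+\iota(X)\,d=\theta(X),
\end{equation}
where $\theta$ is the action of $\gL$ on $C^\bullet\otimes\Q$. In particular
$d_0$ and $d_1$ have rank $n$ and $7n$. Let $s_{i,p}(k)$ be the number of
non-zero elementary divisors of $d_i$, with respect to the lattices
$C^\bullet\otimes\Z_p$, whose valuation is at least $k$.

\begin{lem}\label{compare}
Let $b\ge0$ be such that $p^b\gL$ preserves $M_p$, and let $c\ge2b+2+v_p(N)$.
Then for $i=0,1$ the group $p^{11c}H^i(K_p,A_p)$ is generated by
$s_{i,p}(c-2b-1)$ elements.
\end{lem}
\begin{proof}
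The uniform group $K'=\exp(p^c\gL\otimes\Z_p)$ is the principal congruence
subgroup of level $p^c$. Its index in $K_p$ is at most $p^{9c}$. By
corestriction it suffices to prove the assertion for $p^{2c}H^i(K',A_p)$.

Every element of $K'$ is an ordered product of $p$-adic powers of the elements
$g_k=\exp(p^cX_k)$. Write $[X_j,X_k]=\sum_lc_{jkl}X_l$. Expanding the
exponentials in $\oo\otimes\Z_p$, we get relations
\[
g_jg_k=g_kg_j\prod_lg_l^{a_{jkl}},\qquad
a_{jkl}\equiv p^cc_{jkl}\pmod{p^{2c-1}}.
\]
A continuous cocycle $z$ is determined by the values $z_k=z(g_k)$, and these
satisfy
\[
(g_j-1)z_k-(g_k-1)z_j-g_kg_j\sum_l\Bigl(\prod_{l'<l}g_{l'}^{a_{jkl'}}\Bigr)
\sum_{\nu\ge1}\binom{a_{jkl}}{\nu}(g_l-1)^{\nu-1}z_l=0 .
\]
The left hand sides, for $j<k$, define a map $D_1\colon M_p^8\to M_p^{28}$. Let
$D_0\colon M_p\to M_p^8$ be given by the operators $g_k-1$. Then $D_0$ is
injective and $D_1D_0=0$. After tensoring with $\Q_p/\Z_p$ we have
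\[
H^0(K',A_p)=\ker D_0,\qquad
H^1(K',A_p)\subset\ker D_1/\operatorname{im}D_0 .
\]
By the theory of elementary divisors, the two right hand sides are sums of $n$
and $7n$ groups, respectively, each of which is cyclic or equal to $\Q_p/\Z_p$.

On $M_p$ we have $g_k\equiv1+p^cX_k$ modulo $p^{2c-2b-1}$. Hence
$D_i\equiv p^cd_i$ modulo $p^{2c-2b-1}$. So $D_i$ and $p^cd_i$ have the same
number of elementary divisors of valuation less than $2c-2b-1$. It follows that
all but at most $s_{i,p}(c-2b-1)$ of the summands are killed by $p^{2c}$.
\end{proof}

\begin{prop}\label{locbound}
For $i=0,1$ we have $\sum_p\log|H^i(K_p,A_p)|\ll n\log m$. If $N\gL$ preserves
$M$, the sum is $O(n)$.
\end{prop}
\begin{proof}
Put $u=2+v_p(N)$. The element $g=\exp(p^uX_k)$ preserves $M_p$, and its
reduction modulo $p$ is unipotent. If $p^e\ge n$, then $g^{p^{e+1}}\equiv1$
modulo $p^2$, and so the logarithm $p^{u+e+1}X_k$ preserves $M_p$. Thus in Lemma
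\ref{compare} we can take $p^b\ll p^4n$. By \eqref{homotopy} we have
$s_{i,p}(k)=0$ for $k>b+v_p(\omega)$. With $c=3b+2+v_p(N\omega)$ we find that
$H^i(K_p,A_p)$ has exponent $(pm)^{O(1)}$. Lemma \ref{generators} shows that
only primes $p\ll m^2$ contribute, and that
\begin{equation}\label{summu}
\sum_p\mu_p\log p\ll n .
\end{equation}
The first assertion follows.

Now suppose that $N\gL$ preserves $M$. Then $b=v_p(N)$ is allowed, and $Nd$ is a
differential on $C^\bullet$. Let $Q=H^{i+1}(C^\bullet,Nd)$. The length of a
finite abelian $p$-group $Y$ is the sum over $j\ge0$ of the numbers of
generators of $p^jY$. So Lemma \ref{compare} gives
\[
v_p\bigl(|H^i(K_p,A_p)|\bigr)\le11(3v_p(N)+2)\mu_p+11\sum_{k\ge1}s_{i,p}(k),
\]
and the last sum is at most $v_p(|Q|)$. In view of \eqref{summu} it remains to
show that $\log|Q|\ll n$.

Fix a cubic subfield of $D$. Let $\tL$ be its intersection with $\gL$, and $E$
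its Galois closure. Let $Z\subset C^{i+1}$ be the group of cocycles. By
\eqref{homotopy}, $Q$ is a quotient of $Z/(N^2\omega Z+\theta(N\tL)Z)$. We
filter $Z\otimes\cO_E$ by saturated $N\tL$-stable submodules with quotients of
rank one. Each quotient has a weight $\chi=(\chi_1,\chi_2)\in\Z^2$, and these
weights satisfy \eqref{weights}. The ideal of $\cO_E$ generated by $N^2\omega$
and $\chi(N\tL)$ contains a fixed non-zero multiple of
$\gcd(\omega,\chi_1,\chi_2)$. Since taking coinvariants is right exact,
\[
\log|Q|\le O(n)+\sum_\chi\log\gcd(\omega,\chi_1,\chi_2)
\ll n+n\sum_{p^k\mid\omega}(p^{-2k}+m^{-2})\log p\ll n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N$ with $\Gamma(N)\subset\Gamma$. In the admissible case we also require
that $N\gL$ preserve all $M_m$. The kernel of the restriction
$H^j(\Gamma,M)\to H^j(\Gamma(N),M)$ has $O(n)$ generators and is killed by
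$[\Gamma:\Gamma(N)]$. To prove the statements about $j\ne3$ we may therefore
assume that $\Gamma=\Gamma(N)$.

By Proposition \ref{finite}, Lemma \ref{toloc} and Proposition \ref{locbound},
we have $\log|H^i(\Gamma,A)|\ll n\log m$ for $i=0,1$. In the admissible case the
bound is $O(n)$. By Lemma \ref{generators} all prime divisors of these orders
are $O(m^2)$. The dual lattices belong to the weight
$\tau_2\omega_1+\tau_1\omega_2$, and they are admissible if the $M_m$ are. So
the same statements hold for $A^*$. By \eqref{dual} this settles the degrees
$j\ne3$. Inserting these bounds in \eqref{alt}, for the original group $\Gamma$,
we obtain the asymptotic formula in degree three.
\end{proof}

\end{document}
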